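\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb}

\newcommand{\RR}{\mathbb R}
\newcommand{\NN}{\mathbb N}
\newcommand{\Zb}{\mathsf Z}
\newcommand{\ib}{\mathsf i}
\newcommand{\Ab}{\mathsf A}
\newcommand{\LL}{\mathcal L}
\newcommand{\gf}{\mathfrak g}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title[A sharp bracket inequality]{A sharp bracket inequality for vector fields without common singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X,Y$ be vector fields on an $n$-manifold. Suppose that $X$ has non-zero Poincar\'e--Hopf index on a precompact open set $U$ and that $|X|>2|Y|$ on $\partial U$. We prove that
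$$\max_{\overline U}|[X,Y]|\ \geq\ c\,\Big(\min_{\overline U}(|X|+|Y|)\Big)^{n+1+\varepsilon}$$
for every $\varepsilon>0$, where $c>0$ depends on the fields only through a bound on finitely many derivatives. The exponent $n+1$ is optimal in every dimension. A polynomial bound also holds for iterated brackets of any number of fields.

There are two main consequences. First, if $[X,Y]=O(|X|^\mu)$ with $\mu>n$ near an essential block of $X$, then $Y$ has a zero in that block. Second, if a virtually polycyclic group acts on a closed manifold of non-zero Euler characteristic, with generators $\eta$-close to the identity in a high enough $C^r$ norm, then some point is moved by $O(\eta^N)$ under every generator, for any prescribed $N$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The Poincar\'e--Hopf index produces a zero of one vector field, and it is an old problem to find conditions on brackets under which it produces a zero of several. On closed surfaces of non-zero Euler characteristic, commutativity is enough (Lima \cite{Lima}), and so is nilpotency (Plante \cite{Plante}). Hirsch and Turiel \cite{HT} proved on surfaces that the tracking relation $[Y,X]=fX$ is also enough when $X$ is nowhere flat. In higher dimension, Bonatti \cite{Bo92} treated commuting analytic fields up to dimension four. His question on commuting $C^1$ fields in dimension three was answered under additional hypotheses in \cite{BS,ABS}. All these results start from an exact bracket relation.

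In this paper no relation is assumed. We determine how small the bracket can be, in any dimension, when the index is non-zero and there is no common singularity (Theorem \ref{main}). The estimate then applies to fields that commute only to finite order along a zero set, and to discrete groups, which need not lie in any Lie group action.

Manifolds are without boundary, and all objects are $C^\infty$ unless stated otherwise. We fix an $n$-manifold $M$, embedded in some $\RR^\nu$, and measure lengths in $\RR^\nu$. Let $U\subset M$ be open with compact closure. We write $\|\cdot\|_r$ for the $C^r$ norm on a fixed compact neighborhood of $\overline U$, computed in a fixed finite atlas.

The zero set of $X$ is $\Zb(X)$. If it misses $\partial U$, then $\ib(X,U)$ denotes the Poincar\'e--Hopf index of $X$ on $U$. This integer is invariant under homotopies without zeros on $\partial U$, vanishes if $X$ has no zero in $U$, and equals $\chi(M)$ if $U=M$ is closed. A compact, relatively open subset $K$ of $\Zb(X)$ is an \emph{essential block} if $\ib(X,U)\ne0$ for the small neighborhoods $U$ of $K$.

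An \emph{$s$-fold bracket} of a family of vector fields is a field
$$[Z_0,[Z_1,\dots[Z_{s-1},Z_s]\dots]]$$
with every $Z_j$ in the family. Our main result is the following.

\begin{theorem}\label{main}
Given $U$, integers $k,s\geq1$ and $\varepsilon>0$, there are $r=r(n,s,\varepsilon)$ and $c>0$ with the following property. Let $X,Y_1,\dots,Y_k$ be vector fields of $C^r$ norm at most $1$. Assume that the set
$$W=\Big\{x\in\overline U:\ |X(x)|\leq 2\sum_i|Y_i(x)|\Big\}$$
does not meet $\partial U$, and that $\ib(X,U)\neq0$. Put
$$\rho=\min_{\overline U}\Big(|X|+\sum_i|Y_i|\Big),$$
and let $\beta_s$ be the largest length attained on $W$ by an $s$-fold bracket of $X,Y_1,\dots,Y_k$. Then
$${\rm (a)}\quad \beta_1\geq c\,\rho^{\,n+1+\varepsilon},\qquad\qquad{\rm (b)}\quad \beta_s\geq c\,\rho^{\,9sn}.$$
\end{theorem}

No exponent smaller than $n+1$ can replace that of (a), however large $r$ is (Example \ref{sharp}). Taking $U=M$ and $X=0$ gives:

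\begin{corollary}\label{closed}
Let $M$ be closed with $\chi(M)\neq0$, and let $r$ be as above. If $\|Y_i\|_r\leq1$ and $|[Y_i,Y_j]|\leq\beta$ for $1\leq i,j\leq k$, then at some point all the $Y_i$ have length at most $C\beta^{1/(n+1+\varepsilon)}$. Here $C$ depends only on $M,k,\varepsilon$.
\end{corollary}

The inequality also yields exact zeros from inexact relations.

\begin{corollary}\label{block}
Let $K$ be an essential block of $X$, let $\mu>n$, and let $\mathcal A$ be a set of vector fields defined near $K$. Assume that the bracket of any two elements of $\mathcal A\cup\{X\}$ is $O(|X|^\mu)$ near $K$. Then the elements of $\mathcal A$ have a common zero in $K$.
\end{corollary}

We turn to discrete groups. Let $\Gamma=\Gamma_1\supset\Gamma_2\supset\cdots$ be the lower central series of a group with generators $g_1,\dots,g_k$, and consider the condition
\begin{equation}\label{star}
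\Gamma_{s+1}/\Gamma_{s+2}\ \text{ is finite for some } s\geq1 .
\end{equation}
It holds for abelian and nilpotent groups. More generally it holds for virtually polycyclic groups, since their Hirsch length is finite.

\begin{theorem}\label{group}
Let $M$ be closed with $\chi(M)\ne0$, and let $\Gamma$ satisfy \eqref{star}. For every $N$ there are $r$ and $C$ such that every action of $\Gamma$ on $M$ satisfies
$$\min_{x\in M}\ \max_i|g_i(x)-x|\ \leq\ C\,\big(\max_i\|g_i-\mathrm{id}\|_r\big)^N .$$
\end{theorem}

Thus, along any smooth deformation of the trivial action, the least displacement is a flat function of the parameter. As in \cite{HT}, flatness is the only obstacle to an exact conclusion.

\begin{corollary}\label{analytic}
Let $M$ and $\Gamma$ be as in Theorem \ref{group}, with $M$ analytic. Consider actions of $\Gamma$ that depend on a real parameter $t$, are analytic in $(t,x)$, and are trivial for $t=0$. Then for all small $t$ the action has a fixed point.
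\end{corollary}

\begin{remark}
{\bf (a)} The limiting case $\beta_s=0$ of Theorem \ref{main} contains the common zero theorems of \cite{Lima,Plante,Bo92,BS,ABS} for $C^\infty$ fields on manifolds without boundary. Our argument uses many derivatives, and it does not settle the $C^1$ conjecture of \cite{BS,ABS}.

{\bf (b)} Corollary \ref{block} applies to a field $Y$ that tracks $X$ with tracking function $O(|X|^{n-1+\varepsilon})$. By the \L ojasiewicz inequality, it also applies when $X$ is analytic and $Y$ is a smooth field with $[X,Y]$ flat along $K$. It is false for $\mu=1$, as Lima's fields with $[Y,X]=X$ show; see \cite[Example 3.3]{HT}.

{\bf (c)} For generators $C^1$-close to the identity, true fixed points are known for abelian groups on surfaces \cite{Bo89,Bo90}, for nilpotent groups on $S^2$ \cite{DFF}, and in any dimension for fundamental groups of closed manifolds with first Betti number one \cite{Bo90b}. Theorem \ref{group} restricts neither the dimension nor the Betti number, but it gives only an almost fixed point. We do not know whether a true one exists near the identity in the smooth category. Example \ref{plane} shows the difficulty.
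\end{remark}

The pencil $X+aY$ and Sard's theorem are used in \cite{BS,ABS}. Here the coefficient $a$ becomes a slowly varying, generic polynomial function of time. The index forces the equation $\dot x=X+a(t)Y$ to have a slow solution, which stays slow when $a$ is varied. If the bracket is small, this gives many approximate solutions of the linearized equation. Their number and accuracy are limited by a determinant, and that determinant is the source of the exponent $n+1$.

\section{Other results}

Below, $c$ and $C$ are positive constants that may change from line to line. They never depend on the vector fields or on the small parameters.

The first tool is a quantitative Sard lemma, proved by Yomdin's method of polynomial approximation \cite{Yo}. We use two standard facts \cite[Chapters 3, 6, 7]{vdD}.
\begin{itemize}
\item For a semialgebraic family of sets $S\subset\RR^d\times\RR$, there is a semialgebraic family of maps $t\mapsto y(t)$, defined on the projection of $S$ to $\RR$, with $(y(t),t)\in S$.
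\item In a semialgebraic family of maps of one variable, each domain is a union of a bounded number of points and of open intervals on which all components are $C^1$ and monotone.
\end{itemize}

\begin{lemma}\label{sard}
Let $q\geq2$, $H\geq1$ and $R\geq2$, and let $F\colon[0,1]^d\times[0,1]\to\RR^{d'}$ have $C^q$ norm at most $H$. Consider the set of $t$ for which there is a $y$ such that
\begin{equation}\label{bad}
|F(y,t)|\leq1,\qquad |v|+|dF_{(y,t)}(v,1)|\geq R\quad\text{for all }v\in\RR^d .
\end{equation}
Its measure is at most $CH^{(d+1)/(q-1)}/R$, where $C=C(d,d',q)$.
\end{lemma}

\begin{proof}
Divide the domain into at most $CH^{(d+1)/(q-1)}$ equal cubes, so small that on each of them $F$ and a Taylor polynomial $G$ of degree $q-1$ satisfy $|F-G|\leq1$ and $|dF-dG|\leq1$. Fix one cube. Its points satisfying \eqref{bad} lie in the subset $S$ of the cube where
$$|G|\leq2,\qquad |v|+|dG(v,1)|\geq (R-1)/2\quad\text{for all }v.$$
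These sets $S$ form a semialgebraic family, with $G$, $R$ and the cube as parameters. Choose $y(t)$ as above.

The curve $t\mapsto(y(t),G(y(t),t))$ is bounded and consists of a bounded number of points and monotone pieces. Hence its length is at most $C$. On the other hand, taking $v=y'(t)$ shows that its speed on each piece is at least $cR$. So its domain has measure at most $C/R$. Now sum over the cubes.
\end{proof}

Fix $L\in\NN$. Let $P$ be the space of polynomials $a=(a_1,\dots,a_k)\colon\RR\to\RR^k$ of degree less than $L$, with its monomial basis $\mathcal B$. Let $\Ab\subset P$ be the box where all coefficients lie in $[-1/L,1/L]$. Thus $|a_i(\tau)|\leq1$ for $a\in\Ab$ and $|\tau|\leq1$.

Given $\lambda,\delta\in(0,1)$, put $R=\lambda^{-\delta}$ and define a vector field $D$ on $M\times P$ by
$$D(x,a)=\Big(\lambda^{-1}\Big(X+\sum_ia_i(0)Y_i\Big)(x),\ R^{-2}a'\Big).$$
The $M$-component $\gamma(\sigma)$ of its trajectory through $(x,a)$ satisfies $\gamma(0)=x$ and
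\begin{equation}\label{ode}
\lambda\gamma'(\sigma)=Z_\sigma(\gamma(\sigma)),\qquad Z_\sigma=X+\sum_ia_i(R^{-2}\sigma)Y_i .
\end{equation}
Functions on $M$ are regarded as functions on $M\times P$, so that $D^ju(x,a)=(u\circ\gamma)^{(j)}(0)$.

The next result gives a solution of \eqref{ode} whose derivatives at $0$ are bounded in spite of the factor $\lambda^{-1}$. This notion of slowness goes back to Kreiss \cite{Kr}. No hypothesis on brackets or on non-degeneracy is made.

\begin{proposition}\label{slow}
Fix $L,m,l_0\in\NN$ and $\delta\in(0,1)$. There is $r=r(n,m,\delta)$ such that the following holds for all sufficiently small $\lambda$. Assume that $X,Y_1,\dots,Y_k$ have $C^r$ norm at most $1$, that $|X|>\sum|Y_i|+\lambda$ on $\partial U$, and that $\ib(X,U)\neq0$. Let $u_0,\dots,u_{l_0}$ be maps from $M$ to a fixed Euclidean space with $\|u_l\|_r\leq\lambda^{-2}$.

Then there are $x\in U$, $a\in\Ab$ and vectors $v_e\in T_xM$, $e\in\mathcal B$, such that
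$$|D^ju_l(x,a)|\leq1,\qquad |d(D^ju_l)_{(x,a)}(v_e,e)|<R\qquad(0\leq j\leq m)$$
for every $l$ with $|u_l(x)|\leq1$.
\end{proposition}

\begin{proof}
Let $I(x,a)$ be the set of pairs $(j,l)$, with $0\leq j\leq m$ and $0\leq l\leq l_0$, such that $|D^ju_l(x,a)|\leq1$. We first find $a\in\Ab$ such that, for all $x\in\overline U$ and $e\in\mathcal B$, some $v\in T_xM$ satisfies
\begin{equation}\label{lift}
|v|<R,\qquad|d(D^ju_l)_{(x,a)}(v,e)|<R\quad\text{for all }(j,l)\in I(x,a).
\end{equation}

Choose $q$ with $(m+2)(n+1)/(q-1)<\delta/2$, and let $r=q+m$. On the relevant compact set, each $D^ju_l$ has $C^q$ norm at most $C\lambda^{-m-2}$. Cover $\overline U$ by finitely many closed coordinate cubes. Fix one of them, an element $e\in\mathcal B$, and a non-empty set $I$ of pairs. Apply Lemma \ref{sard} to
$$F=(\#I)^{-1}(D^ju_l)_{(j,l)\in I},$$
with $cR$ in place of $R$. Here $y$ runs over the cube, $t$ is the rescaled $e$-coordinate of $a$, and the other coordinates of $a$ are frozen. By Fubini's theorem, the compact set of $a\in\Ab$ for which \eqref{bad} occurs has measure at most $C\lambda^{\delta/2}$. The number of choices of cube, $e$ and $I$ is bounded. So for small $\lambda$ some $a$ avoids all these sets, and it has the required property. (If $I(x,a)$ is empty, take $v=0$.)

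Fix this $a$. If $y$ is close to $x$, then $I(y,a)\subset I(x,a)$. Hence a vector satisfying \eqref{lift} at $x$ extends to a local field satisfying \eqref{lift} near $x$. Condition \eqref{lift} is convex in $v$, so a partition of unity gives a field $V_e$ satisfying it at every point of $\overline U$.

Write $a'=\sum\alpha_ee$ and put $V=\sum\alpha_eV_e$. Since $|V|\leq CR$, for small $\lambda$ the field
$$X+\sum_ia_i(0)Y_i-\lambda R^{-2}V$$
differs from $X$ on $\partial U$ by less than $|X|$. It has the same index as $X$, and therefore vanishes at some $x\in U$. At this point
$$D(x,a)=R^{-2}(V(x),a')=R^{-2}\sum_e\alpha_e\,(V_e(x),e).$$
If $(j,l)\in I(x,a)$ and $j<m$, then \eqref{lift} gives $|D^{j+1}u_l(x,a)|\leq C/R\leq1$. That is, $(j+1,l)\in I(x,a)$. By induction, $(0,l)\in I(x,a)$ implies $(j,l)\in I(x,a)$ for all $j\leq m$. Take $v_e=V_e(x)$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
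We use $\rho$ only as a lower bound for $|X|+\sum|Y_i|$ on $\overline U$. So we may assume that it is positive and smaller than any fixed constant. The parameters are chosen as follows.
\begin{itemize}
\item For (a), let $s=1$, $\lambda=\rho^{1+\omega}$ and $d=L-n$. Take $\omega>0$ small, $L$ large, and $m\geq L$ so large that
$$(1+\omega)\Big(1+\frac Lm+\frac{nL}{L-n}\Big)\leq n+1+\varepsilon.$$
\item For (b), let $\lambda=\rho^2$, $L=15sn$, $d=5n$ and $m=2L$.
\end{itemize}
In both cases it suffices to prove
\begin{equation}\label{goal}
\beta_s\geq c\,\lambda^{\,s+L/m+nL/d}.
\end{equation}
Indeed, in case (b) the resulting exponent of $\rho$ is $2s+1+6sn\leq9sn$.

Let $N$ be an integer larger than the exponent in \eqref{goal}. Choose $\delta>0$ so small that $R=\lambda^{-\delta}$ satisfies
\begin{equation}\label{R}
R^{3L+1}\leq\rho/\lambda,\qquad R^{2L}\leq\lambda^{-1/10}.
\end{equation}
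Finally, let $r\geq mN+s+1$ be large enough for Proposition \ref{slow}. The proof has five steps.

\medskip
{\bf 1. A slow solution.} Let $u_0$ be the inclusion $M\to\RR^\nu$, multiplied by a positive constant so that $|u_0|\leq1$ on $\overline U$. Let
$$u_l=k^{-1}R^{l-1}(Y_1,\dots,Y_k),\qquad 1\leq l\leq l_0=\lceil1/\delta\rceil+1 .$$
For small $\rho$ these maps have $C^r$ norm at most $\lambda^{-2}$. On $\partial U$ we have $|X|-\sum|Y_i|>|X|/2\geq\rho/3>\lambda$. So Proposition \ref{slow} gives $x$, $a$ and the $v_e$.

Let $\gamma$ be the corresponding solution of \eqref{ode}, and let $w_e(\sigma)$ be its derivative with respect to $(x,a)$ in the direction $(v_e,e)$. From now on we work in a chart of the fixed atlas that contains a ball of uniform radius about $x$. By the conclusion for $u_0$ and the chain rule, the Taylor coefficients at $0$ of order at most $m$ are bounded by $C$ for $\gamma$, and by $CR$ for $w_e$.

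\medskip
{\bf 2. The brackets along the solution.} Let $\widetilde\gamma$ be the Taylor polynomial of $\gamma$ of degree $m$, and let $h=\lambda^{1/m}$. By \eqref{ode}, the Taylor coefficients of $Z_\sigma(\widetilde\gamma(\sigma))$ of order less than $m$ are $O(\lambda)$. Its $m$-th derivative is bounded. Hence
$$|Z_\sigma(\widetilde\gamma(\sigma))|\leq C\lambda\qquad\text{for }|\sigma|\leq h .$$
As long as $\widetilde\gamma(\sigma)\in\overline U$, we therefore have $|X|\leq\sum|Y_i|+C\lambda$ at this point. Since $\lambda/\rho$ is small, it follows that $\sum|Y_i|\geq\rho/3$ there, and then that $\widetilde\gamma(\sigma)\in W$. But $W$ misses $\partial U$, so $\widetilde\gamma([-h,h])\subset W$.

Denote by $Y$ one of the $Y_i$ of greatest length at $x$. We have just seen that $|Y(x)|\geq c\rho$.

Let $B$ be an $s$-fold bracket. On $[-h,h]$ the function $B\circ\widetilde\gamma$ is bounded by $C\beta_s$. It differs there from its Taylor polynomial of degree $mN-1$ by at most $Ch^{mN}=C\lambda^N$. All norms on polynomials of bounded degree are equivalent, so the $j$-th coefficient is at most $Ch^{-j}(\beta_s+\lambda^N)$. Thus the Taylor coefficients of $B\circ\gamma$ of order less than $L$ are bounded by
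\begin{equation}\label{jetB}
C\lambda^{-L/m}(\beta_s+\lambda^N).
\end{equation}

\medskip
{\bf 3. Two responses to a change of $a$.} Let $A(\sigma)$ be the Jacobian matrix of $Z_\sigma$ at $\gamma(\sigma)$, and put
$$\LL=\lambda\frac d{d\sigma}-A(\sigma).$$
For a polynomial or a jet at $\sigma=0$, we write $\|\cdot\|$ for the Euclidean norm of its coefficients. Let $p$ be a real polynomial of degree less than $L$.

If $e$ is the monomial $\tau^j$ in the component corresponding to $Y$, differentiating \eqref{ode} gives $\LL w_e=R^{-2j}\sigma^j\,Y\circ\gamma$. So there is a combination $w_p$ of the $w_e$, linear in $p$, such that
\begin{equation}\label{wp}
\LL w_p=p\cdot Y\circ\gamma,\qquad \|j^Lw_p\|\leq CR^{2L-1}\|p\| .
\end{equation}

Next we solve the same equation approximately by means of brackets. For any time-dependent field $T_\sigma$, equation \eqref{ode} gives
$$\LL(T_\sigma\circ\gamma)=(\lambda\,\partial_\sigma T_\sigma+[Z_\sigma,T_\sigma])\circ\gamma .$$
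Take $T=T^1+\dots+T^s$, where
$$T^1_\sigma=\lambda^{-1}\Big(\int_0^\sigma p\Big)Y,\qquad T^{i+1}_\sigma=-\lambda^{-1}\int_0^\sigma[Z_t,T^i_t]\,dt .$$
The sum telescopes, and $\lambda\,\partial_\sigma T+[Z,T]=pY+[Z,T^s]$. The last term is $\lambda^{-s}$ times a combination of $s$-fold brackets, whose coefficients are polynomials in $\sigma$ of bounded degree and of norm at most $C\|p\|$.

Define $Gp=j^L(T_\sigma\circ\gamma)$ and $z_p=Gp-j^Lw_p$. Both are linear in $p$. By \eqref{jetB} and \eqref{wp},
\begin{equation}\label{small}
\|j^{L-1}\LL z_p\|\leq b\,\|p\|,\qquad b=C\lambda^{-s-L/m}(\beta_s+\lambda^N).
\end{equation}

\medskip
{\bf 4. The two responses differ.} We claim that
\begin{equation}\label{big}
\|Gp\|\geq R^{2L}\|p\|\quad\text{on a subspace of dimension }d+n .
\end{equation}
Choose a coordinate of the chart for which the corresponding component $y(\sigma)$ of $Y\circ\gamma$ satisfies $|y(0)|\geq c|Y(x)|$.

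\emph{Case} (a). We have $|u_1(x)|\leq1$ and $|u_{l_0}(x)|\geq c\rho/\lambda>1$. So $1/R<|u_l(x)|\leq1$ for some $l\geq1$. The conclusion of Proposition \ref{slow} for this $u_l$ shows that the Taylor coefficients of $y$ up to order $L$ are at most $CR|y(0)|$. Those of $1/y$ are then at most $CR^L/|y(0)|$.

The chosen component of $Gp$ is the $L$-jet of $\lambda^{-1}y\int_0^\sigma p$. Multiplying it by $\lambda/y$ gives
$$\|p\|\leq C\lambda R^L\rho^{-1}\|Gp\| .$$
By \eqref{R}, inequality \eqref{big} holds for all $p$. These form a space of dimension $L=d+n$.

\emph{Case} (b). If $p=\sigma^{j-1}$, then $T^i$ is divisible by $\sigma^{j+i-1}$. So the chosen component of $G$ is given by a triangular $L\times L$ matrix with diagonal entries $y(0)/(j\lambda)$. Hence the product of the $L$ singular values of $G$ is at least $c(\rho/\lambda)^L=c\lambda^{-L/2}$.

Each singular value is at most $C\lambda^{-s}$. If fewer than $6n$ of them exceeded $\lambda^{-1/10}$, their product would be at most
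$$C\lambda^{-s(6n-1)-L/10}=C\lambda^{s-L/2},$$
which is impossible for small $\lambda$. Since $6n=d+n$, the claim follows from \eqref{R}.

\medskip
{\bf 5. The determinant.} On the subspace in \eqref{big} we have $\|z_p\|\geq\|p\|$, by \eqref{wp}. Impose the $n$ further conditions $z_p(0)=0$. By \eqref{small}, the space
$$J=\{z_1\sigma+\dots+z_L\sigma^L:\ z_j\in\RR^n\}$$
then contains a subspace of dimension $d$ on which $\|j^{L-1}\LL z\|\leq b\|z\|$.

The map $z\mapsto j^{L-1}\LL z$ on $J$ has a square matrix of order $nL$, with entries bounded by $C$. At least $d$ of its singular values are at most $b$, so its determinant is at most $Cb^d$. But this matrix is block triangular, with diagonal blocks $j\lambda\,\mathrm{Id}_n$ for $1\leq j\leq L$. Therefore $\lambda^{nL}\leq Cb^d$, that is,
$$\beta_s+\lambda^N\geq c\,\lambda^{\,s+L/m+nL/d}.$$
By the choice of $N$, this proves \eqref{goal}. \qed

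\subsection{Proof of Corollary \ref{block}}
Suppose that there is no common zero in $K$. By compactness, the same is true for finitely many $Y_1,\dots,Y_k\in\mathcal A$. Choose a small neighborhood $U$ of $K$ such that $\Zb(X)\cap\overline U=K$ and the bracket estimates hold on $\overline U$. Fix $0<\varepsilon<\mu-n$, and rescale the fields so that their $C^r$ norms are at most $1$.

For small $t>0$, Theorem \ref{main} applies to $X,tY_1,\dots,tY_k$, and $\rho\geq ct$. On $W$ we have $|X|\leq Ct$, so $\beta_1\leq Ct^{1+\mu}$. Hence $t^{n+1+\varepsilon}\leq Ct^{1+\mu}$, which is false as $t\to0$. \qed

\subsection{Proof of Theorem \ref{group}}
Let $\eta=\max\|g_i-\mathrm{id}\|_r$, which we may assume small. Fix $N'=9snN$. Let $I$ be the augmentation ideal of the group algebra $\RR\Gamma$, and put
$$\xi_i=\sum_{l=1}^{N'-1}\frac{(-1)^{l-1}}l(g_i-1)^l\in I .$$

\medskip
{\bf 1. The $s$-fold brackets of the $\xi_i$ lie in $I^{N'}$.} This is a standard argument from Malcev's theory. The $\xi_i$ generate a nilpotent Lie algebra $\gf\subset I/I^{N'}$, with lower central series $\gf=\gf_1\supset\gf_2\supset\cdots$. In $\RR\Gamma/I^{N'}$ we have $\exp\xi_i=g_i$.

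By the Campbell--Hausdorff formula, $\Gamma_j$ maps into $\exp\gf_j$. The same formula shows that an $s$-fold bracket of the $\xi_i$ is congruent modulo $\gf_{s+2}$ to $\log w$, where $w\in\Gamma_{s+1}$ is the corresponding group commutator. By \eqref{star}, a positive power of $w$ lies in $\Gamma_{s+2}$, so $\log w\in\gf_{s+2}$. Thus $\gf_{s+1}=\gf_{s+2}$, and nilpotency gives $\gf_{s+1}=0$.

\medskip
{\bf 2. The $\xi_i$ are almost vector fields.} Let $\RR\Gamma$ act on functions by $gu=u\circ g^{-1}$. Say that an operator $S$, depending on the action, is $O(\eta^j)$ if for every $q$ there is $q'$ such that $\|Su\|_q\leq C\eta^j\|u\|_{q'}$ once $r$ is large enough. Exponents add under composition. For fixed $g\in\Gamma$ we have $g-1=O(\eta)$, so a fixed element of $I^j$ is $O(\eta^j)$. Only finitely many such estimates will be used, and they determine $r$.

We use interpolating vector fields, as in \cite{GV}. Let $\iota\colon M\to\RR^\nu$ be the inclusion, and let $\pi$ be the projection of a tubular neighborhood onto $M$. For $0\leq t\leq N'$ put
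$$Q_i(t,x)=\sum_{l<N'}\binom tl\big((g_i-1)^l\iota\big)(x),\qquad X_i(x)=d\pi_x\big(\partial_tQ_i(0,x)\big).$$
For $j\geq1$, the map $\partial_t^jQ_i$ is $O(\eta^j)$ together with its $x$-derivatives. In particular $X_i=O(\eta)$.

Given $u$, let $\varphi(t,x)=u(\pi(Q_i(t,x)))$. By the chain rule, $\partial_t^{N'}\varphi=O(\eta^{N'})$. Moreover $\partial_t\varphi(0,\cdot)=X_iu$, and $\varphi(j,\cdot)=g_i^ju$ for $j=0,\dots,N'-1$. If $\Delta$ is the forward difference in $t$, it follows that
$$(X_i-\xi_i)u=\partial_t\varphi(0,\cdot)-\sum_{l=1}^{N'-1}\frac{(-1)^{l-1}}l\Delta^l\varphi(0,\cdot).$$
The right side vanishes when $\varphi$ is a polynomial in $t$ of degree less than $N'$. Taylor's formula, applied to $\varphi$ and its $x$-derivatives, now gives $X_i-\xi_i=O(\eta^{N'})$.

\medskip
{\bf 3. Conclusion.} By Steps 1 and 2, the $s$-fold brackets of the $X_i$ are $O(\eta^{N'})$ as operators. Applying them to $\iota$ shows that their lengths are at most $C\eta^{N'}$. Use Theorem \ref{main}(b) with $U=M$, $X=0$ and $Y_i=X_i$. It gives a point $x$ with $|X_i(x)|\leq C\eta^N$ for all $i$.

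Since $g_i\equiv\sum_{j<N'}\xi_i^j/j!$ modulo $I^{N'}$, we have
$$g_i^{-1}(x)-x=\sum_{1\leq j<N'}\frac1{j!}(X_i^j\iota)(x)+O(\eta^{N'}).$$
Each term of the sum is at most $C|X_i(x)|$. So $|g_i^{-1}(x)-x|\leq C\eta^N$. As $g_i$ is uniformly Lipschitz, the same bound holds for $|g_i(x)-x|$. \qed

\begin{proof}[Proof of Corollary \ref{analytic}]
Embed $M$ analytically in $\RR^\nu$. The function
$$t\mapsto\min_{x\in M}\sum_i|g_{i,t}(x)-x|^2$$
is continuous and subanalytic, so it has a convergent Puiseux expansion on each side of $0$ \cite{BM}. By Theorem \ref{group} it is $O(|t|^N)$ for every $N$. Hence it vanishes near $0$.
\end{proof}

\section{Examples}

\begin{example}\label{sharp}
\emph{The exponent $n+1$ is optimal.} For $n=1$, take $X=3\kappa x\,\partial/\partial x$ and $Y=\kappa\,\partial/\partial x$ on $(-1,1)$, with $\kappa\to0$.

Let $n\geq2$, let $\kappa>0$ be small, and put $\ell=\log(1/\kappa)$. Choose a function $f\colon\RR\to[-1,1]$ that vanishes only at $0$, with $f'(0)=1$ and $f(t)=\operatorname{sign}t$ for $|t|\geq1/3$. On $\RR^n$ consider
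$$X=x_2\frac\partial{\partial x_1}+\dots+x_n\frac\partial{\partial x_{n-1}}+\kappa^nf(x_1)\frac\partial{\partial x_n},\qquad Y=\kappa\ell^{-3}\frac\partial{\partial x_1}.$$
The origin is the only zero of $X$. It is non-degenerate, so its index is $\pm1$. Also
$$[Y,X]=\kappa^{n+1}\ell^{-3}f'(x_1)\frac\partial{\partial x_n}.$$

To obtain the boundary condition we change coordinates. Choose $\psi\colon\RR\to[0,1]$ with $\psi(t)=0$ for $|t|\leq1/2$ and $\psi(t)=1$ for $|t|\geq1$. Set $z_j=\kappa^{-(j-1)\psi(x_1)}x_j$ for $1\leq j\leq n$. Measure everything in the coordinates $z$, and let $U$ be the cube $\max|z_j|<1$. The field $\partial/\partial x_1$ becomes
$$T=\frac\partial{\partial z_1}+\ell\,\psi'(z_1)\sum_j(j-1)z_j\frac\partial{\partial z_j}.$$
In the frame $(T,\partial/\partial z_2,\dots,\partial/\partial z_n)$ the components of $X$ are
$$\big(\kappa^\psi z_2,\ \dots,\ \kappa^\psi z_n,\ \kappa^{n-(n-1)\psi}f(z_1)\big).$$
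At each point of $\partial U$, one of them has absolute value at least $\kappa$. The matrix of the frame and its inverse are $O(\ell)$. So for small $\kappa$ we have $|X|\geq c\kappa/\ell>2|Y|$ on $\partial U$.

On $\overline U$ we have $|Y|\geq\kappa\ell^{-3}$. The bracket is supported where $z=x$, so its length is at most $C\kappa^{n+1}$. The $C^r$ norms of $X$ and $Y$ are at most $C_r\ell^{r+1}$. After dividing both fields by this number, the hypotheses of Theorem \ref{main} hold, with
$$\rho\geq c_r\,\kappa\,\ell^{-r-4},\qquad\beta_1\leq C\kappa^{n+1}.$$
Hence no inequality $\beta_1\geq c\rho^{\alpha}$ with $\alpha<n+1$ can hold, for any $r$. We do not know whether $n+1$ remains optimal when $U=M$ is closed.
\end{example}

\begin{example}\label{plane}
\emph{The bracket may be supported far from the points where the fields are small.} Use polar coordinates $(\varrho,\theta)$ on $\RR^2\subset\RR P^2$. The projective fields
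$$X_0=\varrho^2\cos\theta\,\frac\partial{\partial\varrho},\qquad Y_0=\varrho^2\sin\theta\,\frac\partial{\partial\varrho}$$
commute, and the origin is their only common zero on $\RR P^2$.

Choose $\varphi(\varrho)$ equal to $0$ for $\varrho\leq1$, positive for $\varrho>1$, equal to $e^{-1/(\varrho-1)}$ just to the right of $1$, and equal to $\varrho^2$ for $\varrho\geq2$. For $t>0$ let $S_t(\varrho)=\int_0^\varrho(t+\varphi)^{-1}$. Pull back the two coordinate fields of the plane by the embedding $(\varrho,\theta)\mapsto S_t(\varrho)e^{i\theta}$. This gives the commuting, everywhere independent fields
$$X_t=(t+\varphi)\cos\theta\,\frac\partial{\partial\varrho}-\frac{\sin\theta}{S_t}\frac\partial{\partial\theta},\qquad
Y_t=(t+\varphi)\sin\theta\,\frac\partial{\partial\varrho}+\frac{\cos\theta}{S_t}\frac\partial{\partial\theta}.$$
On the unit disc they are constant, of length $t$.

For every $j$ and $\varepsilon>0$ we have $|\varphi^{(j)}|\leq C\varphi^{1-\varepsilon}$ on $[1/2,3]$. So all derivatives of $S_t$ are $O(t^{-1-\varepsilon})$ there, while $S_t\geq1/(2t)$. Hence $1/S_t\to0$ in $C^\infty([1/2,3])$ as $t\to0$.

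Join $(X_t,Y_t)$ to $(X_0,Y_0)$ by a fixed radial cut-off in the annulus $2\leq\varrho\leq3$. The resulting pairs on $\RR P^2$ are bounded in $C^\infty$ and have no common zero. Their bracket tends to $0$ in $C^\infty$ and is supported in the annulus, where $|X|+|Y|$ is bounded below.

Thus no pointwise condition $|[X,Y]|\leq c\,(|X|+|Y|)^N$ forces a common zero, although $\chi(\RR P^2)=1$. In particular, improving the errors in the proof of Theorem \ref{group} to powers of the local displacement would not be enough to produce a true fixed point.
\end{example}

\vskip .3truecm

\emph{AMS Subject Classification:} 37C25, 37C85, 57R25, 58K05.

\emph{Key words:} Vector field. Lie bracket. Common zero. Essential block. Slow solution.

\end{document}
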